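\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=2.5cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{exm}[defn]{Example}
\newtheorem{rmk}[defn]{Remark}
\newtheorem{con}[defn]{Construction}
\theoremstyle{plain}
\newtheorem{thm}[defn]{Theorem}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{lem}[defn]{Lemma}
\newtheorem{cor}[defn]{Corollary}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\Sk}{\mathrm{Sk}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sC}{\mathsf{C}}
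\newcommand{\sD}{\mathsf{D}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\TL}{\mathsf{TL}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}
\title[Derived surface skein modules of closed 3-manifolds]{Derived surface skein modules of closed 3-manifolds and Turaev--Viro invariants at generic $q$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The derived version of the Bar-Natan surface skein module assigns a bigraded homology to every compact 3-manifold. We prove that this homology is finite-dimensional in each quantum degree for every closed 3-manifold that contains an acylindrical surface, and for all fillings of an acylindrical manifold by handlebodies with long meridians. The first class contains a finite cover of every closed hyperbolic 3-manifold. The graded Euler characteristic is an integral power series. It extends the Turaev--Viro invariant at generic $q$ to these closed manifolds, where the usual state sum diverges, and we give a convergent formula for it. The main step is to show that a hyperbolic 3-manifold with geodesic boundary, viewed as a module over the derived skein category of its boundary, has a resolution with finitely many terms in each degree.
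\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Skein theory turns local relations into manifold invariants that can be computed by cutting and gluing. The Temperley--Lieb relations on curves lead to the Turaev--Viro invariants \cite{TV}. Their categorification by dotted surfaces \cite{BN} leads to the skein modules of Asaeda--Frohman \cite{AF} and Kaiser \cite{Ka}, which Goertz \cite{Go} has organized into a TQFT. If this TQFT is to categorify Turaev--Viro theory, a closed 3-manifold should be assigned a homology whose Euler characteristic is a Turaev--Viro invariant. There are two obstacles.

The first is that skein modules glue by a tensor product that is not exact, so one has to pass to a derived theory, as suggested in \cite[Remark 1.2]{Go}. Hogancamp--Rose--Wedrich \cite{HRW} constructed its values on surfaces with boundary and conjectured an extension to 3-manifolds. The blob complex of Morrison--Walker \cite{MW} gives a general way to define such an extension, but no control over its size.

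The second obstacle appears already before categorification. A graded theory has a generic parameter $q$, and then the Turaev--Viro state sum is infinite. Frohman and Kania-Bartoszy\'nska \cite{FKB} analyzed its convergence by means of normal surfaces. For cusped hyperbolic manifolds, Garoufalidis and van der Veen \cite{GV} identified the resulting series with the 3D index \cite{DGG}. A triangulation of a \emph{closed} manifold, however, has vertices. The spheres around them contribute arbitrarily negative powers of $q$, and the normalizing factor $\sum_n[n+1]^2$ diverges. Gang and Yonekura \cite{GY} proposed to reach closed manifolds by a Dehn filling formula. This formula has been proved for fillings that leave a cusp \cite{CHR}, but we know of no proof that it defines an invariant of closed manifolds; see \cite[Section 6.3]{Wh}.

In this paper we overcome both obstacles for a large class of closed 3-manifolds.

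\subsection{Finiteness for closed 3-manifolds}
For a compact 3-manifold $M$ and a curve $c\subset\partial M$, we define a homology $\cH(M;c)=\bigoplus\cH_{i,j}(M;c)$, with homological degree $i$ and quantum degree $j$. The definition involves no triangulation, and the part with $i=0$ is the Bar-Natan skein module.

We call a compact oriented 3-manifold \emph{acylindrical} if each component carries a hyperbolic metric with non-empty totally geodesic boundary. A closed oriented surface in a closed 3-manifold is \emph{acylindrical} if cutting along it gives an acylindrical manifold.

\begin{thmx}[Theorem \ref{thm:closed}]\label{thmA}
Let $M$ be a closed connected oriented 3-manifold. Suppose that
\begin{enumerate}[(i)]
\item $M$ contains an acylindrical surface, or
\item $M$ is obtained by gluing handlebodies to an acylindrical manifold $N$, and every meridian of these handlebodies has length at least $L(N)$ in $\partial N$. Here $L(N)$ is a constant depending only on $N$.
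\end{enumerate}
Then $\bigoplus_i\cH_{i,j}(M)$ is finite-dimensional for every $j$ and zero for $j<0$. Hence
\[
\TV(M):=\sum_{i,j}(-1)^iq^j\dim\cH_{i,j}(M)\ \in\ 1+q\ZZ[[q]]
\]
is a well-defined diffeomorphism invariant.
\end{thmx}

\begin{corx}[Corollary \ref{cor:virtual}]
Every closed oriented hyperbolic 3-manifold has a finite cover $M$ such that the conclusion of Theorem \ref{thmA} holds for $M$ and all of its finite covers.
\end{corx}

Some hypothesis is needed: for the 3-torus, already $\cH_{0,0}$ is infinite-dimensional \cite{AF}. For hyperbolic $M$, the finiteness of $\cH_{0,j}(M)$ follows from that of the set of incompressible surfaces of bounded genus. The content of Theorem \ref{thmA} is the control of all higher homology at once.

\subsection{A convergent formula}
Let $\Sigma\subset M$ be an acylindrical surface and let $N$ be the result of cutting along it. For multicurves $c,c'\subset\Sigma$, let $\TV(N;c\sqcup c')$ and $\la c,c'\ra=\TV(\Sigma\times I;c\sqcup c')$ be the Turaev--Viro state sums with these boundary curves, see Definition \ref{def:statesum}. They involve no interior vertices and converge in $\ZZ[[q]]$. The next result justifies our notation for the Euler characteristic.

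\begin{thmx}[Theorem \ref{thm:formula}]
Let $\Omega_r$ be the set of multicurves of length at most $r$ in some hyperbolic metric on $\Sigma$. The matrix $G_r=(\la c,c'\ra)_{c,c'\in\Omega_r}$ is invertible over $\ZZ[[q]]$, and in the $q$-adic topology
\[
\TV(M)=\lim_{r\to\infty}\ \sum_{c,c'\in\Omega_r}(G_r^{-1})_{cc'}\,\TV(N;c\sqcup c').
\]
In particular, the limit exists and does not depend on $\Sigma$.
\end{thmx}

\subsection{Hyperbolic manifolds as objects of the skein category}
Gluing along a closed surface involves a sum over infinitely many multicurves, so finiteness of the pieces does not imply finiteness of the result. We prove a stronger property of the pieces.

\begin{thmx}[Theorem \ref{thm:resolution}]\label{thmD}
Let $N$ be acylindrical. As a module over the derived skein category of $\partial N$, it has a resolution by shifted representable modules $q^{d}c$, with finitely many terms for each $d$. In each term, the length of the multicurve $c$ is at most a constant multiple of $d$.
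\end{thmx}

To find the generators of a module, we test it on geodesic multicurves decorated with categorified Jones--Wenzl projectors. By a theorem of Birman--Series \cite{BS}, the vertices of a cell structure on $\partial N$ can be placed at a definite distance from all simple geodesics. The Gauss--Bonnet formula then shows that long test curves only detect classes of high degree.

\begin{rmk}
Section \ref{sec:complex} adapts ideas from \cite{MW}, in particular the small blobs lemma and the gluing formula. We give proofs for our model and do not use a comparison with theirs. The complexes of handlebodies are those of Rozansky \cite{Ro2} and Willis \cite{Wi}, as used in \cite{HRW}. Our treatment of 2-handles is a derived counterpart of the Kirby color of \cite{HRW2}, and the use of normal surfaces to bound degrees follows \cite{FKB}. Handlebody fillings with long meridians were studied by Lackenby \cite{La}.
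\end{rmk}

\begin{rmk}
We expect Theorem \ref{thmA} to hold for all closed hyperbolic 3-manifolds, but we do not prove this. Our argument does not apply to gluing along tori, whose skein category is not semisimple in degree zero. For the same reason we do not compare $\TV(M)$ with the series of \cite{GY}.
\end{rmk}

\subsection*{Conventions}
Manifolds are smooth, skeins are unoriented, and coefficients are in $\QQ$. \emph{Degree} means quantum degree, which all differentials preserve. We write $q^dC$ and $C[h]$ for the quantum and homological shifts, and $C\succeq d$ if the homology of $C$ vanishes in degrees less than $d$. A complex is of \emph{finite type} if $C\succeq d$ for some $d$ and its homology has finite total dimension in each degree. It then has an Euler characteristic $\chi_q(C)\in\ZZ((q))$. A complex is \emph{built from} a family of complexes if, up to quasi-isomorphism, it has an exhaustive filtration $F_0\subset F_1\subset\cdots$ whose subquotients are sums of homological shifts of members of the family. Lower bounds on degrees pass to such complexes. We set $\delta=q+q^{-1}$.

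\section{The derived surface skein complex}\label{sec:complex}
In this section we define the complex and prove a gluing formula for it.

\subsection{Definition and first properties}
Let $A=\QQ[x]/(x^2)$, with $\deg 1=-1$ and $\deg x=1$, and let $\Sk(M;c)$ be the associated surface skein module \cite[Definition 2.7]{Go}. A surface $S$ with $k$ dots has degree $2k-\chi(S)$. For the ball, dotted disks give an isomorphism $\Sk(B^3;c)\cong A^{\otimes\pi_0(c)}$.

\begin{defn}
Let $M$ be a compact 3-manifold, possibly with corners, and $c\subset\partial M$ a closed 1-manifold. Fix the germ along $\partial M$ of a surface meeting $\partial M$ transversely in $c$. All surfaces are required to have this germ.

A \emph{configuration} is a pair $p=(B,S)$, where $B\subset\operatorname{int}M$ is a finite disjoint union of closed balls and $S$ is an undotted surface transverse to $\partial B$. Set $(B,S)\le(B',S')$ if $B\subset B'$ and $S,S'$ agree outside a compact subset of $\operatorname{int}B'$. Identifying $p$ and $p'$ when $p\le p'\le p$ gives a poset $\cP$.

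Let $F(p)$ be the span of the dotted surfaces that agree with $S$ outside a compact subset of $\operatorname{int}B$, modulo isotopies and skein relations in $\operatorname{int}B$. Up to a shift this is $\Sk(B;S\cap\partial B)$, and $F$ is a functor on $\cP$. The \emph{derived surface skein complex} is its homotopy colimit
\[
C_k(M;c)=\bigoplus_{p_0<\dots<p_k}F(p_0),
\]
with the simplicial differential. We denote its homology by $\cH(M;c)$.
\end{defn}

The poset of a disjoint union is the product of the posets. The shuffle map $C(M;c)\otimes C(M';c')\to C(M\sqcup M';c\sqcup c')$ is therefore a quasi-isomorphism, and it is associative and commutative. Gluing along parts of the boundary induces an inclusion of posets, and hence a chain map.

\begin{lem}\label{lem:ball}
If $M$ is a union of balls, the projection $C(M;c)\to\Sk(M;c)$ is a quasi-isomorphism.
\end{lem}
\begin{proof}
Any finite set of configurations lies below one for which $B$ is the complement of a thin collar. So $\cP$ is filtered, and the homotopy colimit equals the colimit.
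\end{proof}

Fix a metric on $M$. The \emph{size} of $(B,S)$ is the sum of the diameters of the components of $B$.

\begin{lem}\label{lem:isotopy}
Let $g_t$, $0\le t\le1$, be an isotopy supported in $\operatorname{int}M$, and let $z$ be a cycle. Then $g_0z$ and $g_1z$ are homologous. If all configurations in all $g_tz$ have size less than $r$, the homology can be chosen to use only configurations of size less than $r$.
\end{lem}
\begin{proof}
By compactness it suffices to compare $g_tz$ with $g_{t_0}z$ for $t$ near $t_0$, and we may assume $g_{t_0}=\mathrm{id}$. For the finitely many $p=(B_p,S_p)$ in $z$, choose slightly larger unions of balls $B_p^+$, monotonically in $p$. Cover the support of the isotopy by finitely many balls $D$ that are much smaller than the widths of all collars $B_p^+\setminus B_p$. For $t$ near $t_0$, the fragmentation lemma \cite{PS} writes $g_t$ as a product of diffeomorphisms $C^1$-close to the identity, one supported in each $D$. These factors move $B_p$ and $B_p^+$ arbitrarily little, so it suffices to treat a single factor $g$, supported in $\operatorname{int}D$.

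After a small perturbation to achieve transversality, put $\tau(p)=(B_p\sqcup D,S_p)$ if $D\cap B_p=\emptyset$, and $\tau(p)=(B_p^+,S_p)$ otherwise. Then $\tau$ is monotone and $p\le\tau(p)\ge gp$. The two resulting maps $F(p)\to F(\tau(p))$ agree, since $g$ is isotopic to the identity in $D$. The two prism operators give the required homology. The size of $\tau(p)$ can be made arbitrarily close to that of $p$.
\end{proof}

\begin{rmk}\label{rmk:germ}
The surfaces in a chain agree near $\partial M$. By cutting off the generating vector field, Lemma \ref{lem:isotopy} therefore extends to all isotopies of $M$ that preserve the germ. By uniqueness of collars, $\cH(M;c)$ is independent of the germ up to canonical isomorphism, and attaching a product collar induces an isomorphism. Since all skein relations take place in balls, we also obtain $\cH_0(M;c)=\operatorname{colim}F=\Sk(M;c)$.
\end{rmk}

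\begin{lem}[Small balls]\label{lem:small}
Let $\cP'\subset\cP$ be downward closed. Suppose that for each compact $K\subset\operatorname{int}M$ it contains all configurations of sufficiently small size with balls in $K$. Then the subcomplex $C(\cP')\subset C(M;c)$ has the same homology as $C(M;c)$.
\end{lem}
\begin{proof}
For $p=(B,S)$, let $C_p$ be the subcomplex on the configurations $\le p$. It is a resolution of $F(p)$. Let $C_p^r\subset C_p$ be the subcomplex on the configurations of size less than $r$ with balls in $\operatorname{int}B$. We claim that $C^r_p\to F(p)$ is onto, and that there is a constant $L_p$ such that every cycle of the augmented complex $C_p^r$ bounds in $C_p^{L_pr}$.

Such a cycle $z$ lies below a configuration $p'$ obtained by shrinking the balls of $p$ slightly, and $F(p')\cong F(p)$. In fixed coordinates on $B$, choose an isotopy $g_t$ of $\operatorname{int}B$ that rescales the balls of $p'$ linearly until they have size less than $r$. Then $F(g_1p')\cong F(p)$, which gives surjectivity. Along the isotopy, sizes in $z$ grow by at most a factor depending on the coordinates. By Lemma \ref{lem:isotopy}, $z$ is homologous to $g_1z$, and $g_1z$ bounds its cone with vertex $g_1p'$. This proves the claim.

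Let $\mathcal Q\subset\cP$ be finite. Using the claim and induction on $k$, we construct a chain map $\sigma\colon C(\mathcal Q)\to C(M;c)$, compatible with the augmentations, that sends the summand of $p_0<\dots<p_k$ into $C^{r_k}_{p_k}$. Here $r_k=L^kr_0$ with $L=\max_{p\in\mathcal Q}L_p$. For small $r_0$, the image lies in $C(\cP')$. Since the $C_p$ are resolutions, $\sigma$ is homotopic to the inclusion by a homotopy sending the same summand into $C_{p_k}$. This homotopy maps $C(\mathcal Q\cap\cP')$ into $C(\cP')$. Hence every relative cycle is a relative boundary.
\end{proof}

\subsection{Derived skein categories and gluing}
\begin{defn}
Let $\Sigma$ be a compact surface, possibly disconnected, with $2l$ marked boundary points, and let $J$ be an open interval. The non-unital dg category $\sC(\Sigma)$ has objects $(t,c)$, where $t\in J$ and $c\subset\Sigma$ is a 1-manifold bounding the marked points. Its morphisms from $(s,c)$ to $(t,c')$ are $q^lC(\Sigma\times[s,t];c,c')$, with product germs, if $s<t$, and zero otherwise. Composition is given by gluing. We write $\sH(\Sigma)$ for the linear category with objects $c$ and morphisms $q^l\cH(\Sigma\times I;c,c')$.

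A module over $\sC(\Sigma)$ is \emph{steady} if all product surfaces $c\times[s,t]$ act by quasi-isomorphisms. Its homology is then a module over $\sH(\Sigma)$, and we often omit $t$ from the notation.
\end{defn}

A 3-manifold with a collar $\Sigma\times J$ defines a steady module, whose value on $(t,c)$ is the complex of the manifold truncated at level $t$. In $\sH(\Sigma)$ isotopic curves are isomorphic, and a curve with a trivial circle is isomorphic to the sum of two copies of the remaining curve, shifted by $q^{\pm1}$.

For a dg category $\sC$ and a bimodule $Z$, we write
\[
\sB(\sC;Z)=\bigoplus_{k\ge0}\ \bigoplus_{x_0,\dots,x_k}Z(x_k,x_0)\otimes\sC(x_0,x_1)\otimes\dots\otimes\sC(x_{k-1},x_k)[k]
\]
for the Hochschild complex. If $Z(y,x)=Y(y)\otimes X(x)$, this is the bar complex $\sB(X,\sC,Y)$. For a set $\cO$ of curves, the subscript $\cO$ denotes the corresponding full subcategory.

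\begin{lem}\label{lem:ss}
For a steady bimodule $Z$, there is a spectral sequence converging to the homology of $\sB(\sC(\Sigma)_\cO;Z)$, whose second page is the Hochschild homology of $\sH(\Sigma)_\cO$ with coefficients in the homology of $Z$.
\end{lem}
\begin{proof}
Filter by $k$. The first page is $\bigoplus_{t_0<\dots<t_k}E_k$, where $E_\bullet$ is the simplicial vector space computing this Hochschild homology. We claim that forgetting the $t_i$ is a quasi-isomorphism for every simplicial vector space $E_\bullet$. Both sides are exact in $E_\bullet$ and commute with sums, so it suffices to consider $E_\bullet=\QQ[\Delta^m]$. We then obtain the chains on the poset $\{0,\dots,m\}\times J$, where $(i,s)<(j,t)$ if $i\le j$ and $s<t$. Every finite subset has a lower bound, so this poset is contractible.
\end{proof}

Consequently, the homology does not change if we shrink $J$, or if we replace $\cO$ by a subset that generates it under sums and shifts. Moreover, the action map
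\begin{equation}\label{eq:yoneda}
\sB\bigl(X,\sC(\Sigma)_\cO,\sC(\Sigma)(-,c)\bigr)\to X(c)
\end{equation}
is a quasi-isomorphism whenever $X$ is steady and $c$ is isomorphic to a sum of shifts of curves in $\cO$. The same holds with the two sides exchanged.

\begin{thm}[Gluing]\label{thm:gluing}
Let $\Sigma\times J\subset M$ be a product neighborhood of a properly embedded surface, in which $c$ consists of $2l$ vertical lines. Let $Z$ be the bimodule formed by the complexes of $M\setminus(\Sigma\times(s,t))$ for $s\le t$, where for $s=t$ we cut along the level $t$. Then gluing defines a quasi-isomorphism
\[
q^l\,\sB(\sC(\Sigma);Z)\to C(M;c).
\]
\end{thm}
\begin{proof}
A \emph{cut} of a configuration $(B,S)$ is a level $\Sigma\times\{t\}$ that misses $B$ and is transverse to $S$, together with the germ of $S$ along it. The configurations that have a cut form a downward closed subset $\cP'$. Balls of small total diameter miss an open set of levels, so by Sard's theorem Lemma \ref{lem:small} applies to $\cP'$.

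Let $\check C$ be the double complex whose $k$-th column is the sum, over all choices of $k+1$ levels with germs, of the complexes of $M$ cut along these levels. The part of $\check C$ over a chain $p_0<\dots<p_r$ is $F(p_0)$ tensored with the chains of the full simplex on the set of cuts of $p_r$. Hence $\check C\to C(\cP')$ is a quasi-isomorphism.

By Remark \ref{rmk:germ}, the homologies of the pieces and the gluing maps between them depend only on the curves in the levels, and not on the germs. The proof of Lemma \ref{lem:ss} thus applies to $\check C$. Its second page is the Hochschild homology of the category obtained from $\sH(\Sigma)$ by repeating each object once for every germ. The shuffle map $q^l\sB(\sC(\Sigma);Z)\to\check C$ selects the product germs, so it is an isomorphism on the second page.
\end{proof}

\section{Handles and normal surfaces}\label{sec:handles}
We now compute with manifolds built from handles of index at most two. The outcome is a lower bound on degrees in terms of normal surfaces.

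\subsection{Inserting projectors}
For a disk with marked points, $\sH$ is Bar-Natan's category of tangles, by Lemma \ref{lem:ball}. Let $e_i$ be the Temperley--Lieb generators on $n$ strands, and let $\sigma_i=(qe_i\to1)$ be the saddle complex, with $1$ in homological degree zero. Following Rozansky \cite{Ro}, let $P_n$ be the direct limit of the complexes $(\sigma_1\cdots\sigma_{n-1})^m$ under the inclusions $1\subset\sigma_i$. This is a model of the categorified Jones--Wenzl projector \cite{CK}. We need two properties.
\begin{enumerate}[(P1)]
\item In homological degree zero, $P_n$ is the identity tangle. In homological degree $r$ it is a sum of terms $q^re_{i_1}\cdots e_{i_r}$, each obtained from the identity by $r$ saddles.
\item A closed planar diagram of projectors has an acyclic complex if two adjacent strands at one end of some projector are joined by an arc.
\end{enumerate}
The first is clear. The second holds because sliding the arc through $m$ full twists gives a homotopy equivalent complex in homological degrees at least $m$, see \cite{Ro}.

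\begin{con}\label{con:insert}
Let $Q\subset\Sigma$ be a disjoint union of squares, each crossed by a curve $c$ in parallel strands. For a tangle $D$ in $Q$, let $c_D$ be obtained by substituting $D$ into $c$. Let $P$ be the product of one projector for each square, regarded as a module over $\sC(Q)$ through the projection to $\sH(Q)$. Extension by products gives a functor $\sC(Q)\to\sC(\Sigma)$. For a steady module $K$ over $\sC(\Sigma)$, put
\[
K\la c,Q\ra=\sB(K,\sC(Q),P).
\]
Filter this complex by the homological degree of $P$. By Lemma \ref{lem:ss}, a term $q^rD$ contributes the homology of $q^rK(c_D)[r]$, and the first differential is induced by that of $P$.

If $K$ comes from a 3-manifold $M$, we write $C(M;c)\la Q\ra$. Extending by products outside $Q\times J$, we may then equally well truncate $M$ only over $Q$. In this form, insertions in disjoint sets of squares can be iterated, and they commute with Theorem \ref{thm:gluing} for surfaces disjoint from $Q\times J$. If $M$ is a ball, we obtain the Khovanov complex of the planar diagram with projectors, by Lemma \ref{lem:ball}.
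\end{con}

\subsection{Handlebodies}
Let $V$ be a union of handlebodies, cut into balls by disjoint disks. Let $c\subset\partial V$ meet the disks transversely in $2l$ points, and let $Q$ be a union of squares as above, disjoint from the disks. We may assume that each disk contains an even number of points, since otherwise all complexes below are zero.

Let $\sD$ be the category whose objects $a$ consist of one crossingless matching in each disk. If $\nu(a,b)$ is the number of circles in $a\cup b$, then $\sD(a,b)=q^lA^{\otimes\nu(a,b)}$. Thus $\sD$ is non-negatively graded, and its degree zero part is spanned by the identities. Placing $a$ on one side of the disks and $a'$ on the other gives a collection of circles on the boundaries of the balls. Denote their number by $\kappa(a,a')$. For $a=a'$, filling these circles by disks gives a surface $S_a$ with boundary $c$ and $\chi(S_a)=\kappa(a,a)-l$.

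Call an arc in the boundary of a disk \emph{marked} if the strands through it run in parallel into a square on each side of the disk. Call $a$ \emph{reduced} if it joins no two points on the same marked arc.

\begin{prop}\label{prop:handlebody}
We have $C(V;c)\la Q\ra\succeq\min\{-\chi(S_a)\mid a\text{ reduced}\}$, and the complex is acyclic if no $a$ is reduced. The complex $C(V;c)$ is of finite type, with Euler characteristic
\[
\la c\ra_V:=\sum_{a,a'}(\Gamma^{-1})_{aa'}\,\delta^{\kappa(a,a')},\qquad\text{where }\Gamma_{ab}=\delta^{\nu(a,b)}.
\]
\end{prop}
\begin{proof}
By Theorem \ref{thm:gluing} and Lemmas \ref{lem:ball} and \ref{lem:ss},
\begin{equation}\label{eq:handlebody}
C(V;c)\la Q\ra\simeq\sB(\sD;q^lZ),
\end{equation}
where $Z(a,a')$ is the Khovanov complex of the diagrams on the boundaries of the balls. A saddle changes the number of circles by at most one, so $Z(a,a')\succeq-\kappa(a,a')$ by (P1). If $a$ is not reduced, it joins two adjacent points on a marked arc, and $Z(a,a')$ is acyclic by (P2).

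A matching $b$ can be changed into $b'$ by reconnecting two arcs $l-\nu(b,b')$ times, and each step changes $\kappa$ by at most one. As $l-\nu(b,b')$ is the lowest degree of $\sD(b,b')$, any chain of morphisms between $a$ and $a'$ has total degree at least $\kappa(a,a')-\kappa(a,a)$. So the summands of \eqref{eq:handlebody} with given $a$ lie in degrees at least $l-\kappa(a,a)$. This proves the bound.

For $Q=\emptyset$, use the normalized Hochschild complex, in which all morphisms have positive degree. It is finite-dimensional in each degree, with Euler characteristic $\sum_k(-1)^k\operatorname{tr}\bigl(q^l\delta^{\kappa}(q^l\Gamma-1)^k\bigr)=\operatorname{tr}(\delta^\kappa\Gamma^{-1})$.
\end{proof}

\begin{exm}[The annulus]\label{exm:annulus}
Let $[m]$ denote $m$ parallel essential circles in the annulus. Morphisms from $[m]$ to $[m']$ are computed by a solid torus with $m+m'$ longitudes. Cutting along one meridian disk gives $q^lZ=\sD$ in \eqref{eq:handlebody}. So the morphism spaces are non-negatively graded and of finite type. The degree zero part lies in homological degree zero and has the rotated matchings $S^1\times a$ as a basis. The Euler characteristic is the number of matchings, so the part of positive degree has Euler characteristic zero.

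A compressible torus evaluates to $2$. Hence the degree zero part is the Temperley--Lieb category $\TL$ with loop value $2$, which is semisimple over $\QQ$. The class of its $m$-th Jones--Wenzl idempotent $f_m$ is the Chebyshev polynomial $U_m$, where $z^k$ stands for $[k]$ and $U_0=1$, $U_1=z$, $zU_m=U_{m+1}+U_{m-1}$.
\end{exm}

\subsection{Attaching 2-handles}
A \emph{truncated cell structure} on $N$ is a decomposition into polyhedra with all vertices on $\partial N$, each vertex being the end of exactly one interior edge. We call the interior edges \emph{long} and the edges in $\partial N$ \emph{short}, and we require that they alternate around each interior face. Removing a neighborhood of the long edges leaves a union of handlebodies $V$, which the interior faces cut into balls. We recover $N$ by attaching a 2-handle along the meridian $\mu_e$ of each long edge $e$. Let $c\subset\partial N$ be in general position.

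\begin{defn}\label{def:statesum}
For a coloring $n=(n_e)$ of the long edges by non-negative integers, put $|n|=\sum_en_e$ and
\[
w(n;c)=\prod_eU_{n_e}(\delta)\cdot\Bigl\la c\cup\prod_eU_{n_e}(\mu_e)\Bigr\ra_V,
\]
where powers of $\mu_e$ denote parallel copies. The \emph{Turaev--Viro state sum} is $\TV(N;c)=\sum_nw(n;c)$, whenever this converges $q$-adically.
\end{defn}

This is the usual state sum: $U_n(\mu_e)$ is the closure of a Jones--Wenzl idempotent, and $\Gamma^{-1}$ is the Temperley--Lieb copairing on the faces. For an ideal triangulation and $c=\emptyset$, the summand is the product of the quantum dimensions of the edges and the tetrahedral networks, divided by the theta networks of the faces.

A surface $S$ with boundary $c$ is \emph{normal} if it meets each polyhedron in disks and each interior face in arcs, none of which has both ends on the same long edge of that face. We put no bound on the number of sides of the disks. The \emph{weight} $n(S)$ records the intersections with the long edges. We may also mark some short edges, by placing a square along each side of each of them. Then $S$ is \emph{reduced} if no arc in a face has both ends on the same marked edge.

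\begin{prop}\label{prop:filtration}
Let $Q$ be the union of the squares along the marked edges. Then $C(N;c)\la Q\ra$ is quasi-isomorphic to a filtered complex with one subquotient $\gr_n$ for each coloring $n$, and
\[
\gr_n\succeq\min\{-\chi(S)\mid S\text{ reduced normal},\ n(S)=n\},
\]
where $\min\emptyset=\infty$. If $Q=\emptyset$, then $\gr_n$ is of finite type and $\chi_q(\gr_n)=w(n;c)$.
\end{prop}
\begin{proof}
Let $\sA$ be the dg category of the union of the attaching annuli. Its objects are generated by the curves $[n]$, which have $n_e$ circles in the annulus of $e$. Theorem \ref{thm:gluing} gives $C(N;c)\la Q\ra\simeq\sB(X,\sA,W)$, where $X=C(V;c\cup-)\la Q\ra$ and $W([n])\simeq A^{\otimes|n|}$. Order the colorings linearly so that $|n|$ is non-decreasing. Let $F_n=\sB(X,\sA_{\le n},W)$, where only the curves $[m]$ with $m\le n$ are used, and let $\gr_n$ be the quotient of $F_n$ by its predecessor.

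\smallskip\noindent\textbf{The degree bound.} Consider the steady module
\[
\bar X=\operatorname{Cone}\bigl(\sB(X,\sA_{<n},\sA)\to X\bigr).
\]
The complex $\gr_n$ is spanned by the words in which $[n]$ occurs. Split each word at the first occurrence, and filter by the length of the second part. This shows that $\gr_n$ is built from tensor products of $\bar X([n])$, morphism complexes of $\sA_{\le n}$, and one factor $W([m])$ with $m\le n$. The last two types of factors are $\succeq0$ and $\succeq-|n|$, respectively.

Place a square across each attaching annulus between any two consecutive faces, and call their union $Q'$. We claim that the maps
\[
\bar X([n])\longrightarrow\bar X\la[n],Q'\ra\longleftarrow X\la[n],Q'\ra
\]
are quasi-isomorphisms. A non-identity term of the projectors has fewer than $n_e$ through-strands in some square. Up to trivial circles it therefore gives a curve $[m]$ with $m<n$, on which $\bar X$ is acyclic by \eqref{eq:yoneda}. This treats the first map. The cone of the second is built from tensor products with a factor $\sA([m],-)\la[n],Q'\ra$, where $m<n$. Then $m_e<n_e$ for some $e$. Every matching in a meridian disk of the corresponding solid torus joins two of the $n_e$ marked points, so this factor is acyclic by Proposition \ref{prop:handlebody}.

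Now apply Proposition \ref{prop:handlebody} to $X\la[n],Q'\ra$. Capping off $S_a$ in the 2-handles turns a reduced matching into a reduced normal surface $S$ with $\chi(S)=\chi(S_a)+|n|$. The bound follows.

\smallskip\noindent\textbf{The Euler characteristic.} Let $Q=\emptyset$ and apply Lemma \ref{lem:ss} to $F_n$. By Example \ref{exm:annulus}, we may compute the second page using the idempotents $f_m=\bigotimes_ef_{m_e}$ with $m\le n$ as objects. Between these, the degree zero morphisms are spanned by the identities. So the normalized bar complex is of finite type. The morphism spaces of positive degree still have Euler characteristic zero, since the change from the $[m]$ to the $f_m$ is unitriangular. Hence only words of length zero contribute, and
\[
\chi_q(F_n)=\sum_{m\le n}\chi_q(X(f_m))\,\chi_q(W(f_m))=\sum_{m\le n}w(m;c).\qedhere
\]
\end{proof}

\section{An area estimate}\label{sec:area}
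Let $N$ be acylindrical and $\Sigma=\partial N$. In this section we bound the Euler characteristic of normal surfaces in $N$ and in $\Sigma\times I$. A \emph{multicurve} is an isotopy class of closed 1-manifolds without trivial components. The empty curve is allowed.

\begin{con}\label{con:cells}
By Kojima \cite{Ko}, $N$ has a truncated cell structure consisting of compact convex hyperbolic polyhedra, with all dihedral angles in $(0,\pi)$. By Birman--Series \cite{BS}, the union of all complete simple geodesics is nowhere dense in $\Sigma$. Move the vertices slightly in $\Sigma$, off the closure of this union, and replace all edges by geodesic segments. There is then an $\eta>0$ such that all simple closed geodesics stay at distance more than $\eta$ from the vertices. The cells of $\Sigma$ remain convex. We give $\Sigma\times I$ the product structure, whose long edges lie over the vertices.

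The interior faces of $N$ need no longer be totally geodesic, but the following property survives. Lift a polyhedron to $\mathbb H^3$, let $e$ be an edge of a face $f$, and let $y\notin e$ lie on another edge of $f$. Then
\begin{equation}\label{eq:halfplane}
\text{$e$ and $y$ span a half-plane close to the original half-plane of $f$ at $e$,}
\end{equation}
uniformly in $y$. Indeed, either $y$ lies on an edge adjacent to $e$, and the half-plane is spanned by these two edges, or $y$ is at a definite distance from the line through $e$.

We represent each multicurve $c$ by parallel copies of geodesics and write $|c|$ for its number of intersections with the short edges. The length of $c$ is at most a constant multiple of $|c|$. In particular, only finitely many multicurves have $|c|$ below a given bound.
\end{con}

\begin{prop}\label{prop:area}
There is an $\varepsilon>0$ such that the following holds for all multicurves $c,c'$.
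\begin{enumerate}[(i)]
\item A normal surface $S\subset N$ with boundary $c$ satisfies $-\chi(S)\ge\varepsilon|n(S)|$. If $S$ is reduced along all short edges, then also $-\chi(S)\ge\varepsilon|c|$.
\item A normal surface $S\subset\Sigma\times I$ from $c'$ to $c$ satisfies $-\chi(S)\ge\varepsilon|n(S)|$. If $S$ is reduced along the short edges at the end containing $c$, then also $-\chi(S)\ge\varepsilon(|c|-|c'|)$.
\end{enumerate}
\end{prop}
\begin{proof}
The disks of $S$ decompose it into polygons, whose vertices lie on the edges of the cell structure. Perturb the boundary curves into broken geodesics with pairwise distinct vertices. Their total curvature $\rho$ can be made arbitrarily small. We will choose positions for the interior vertices, and replace each side of each polygon by a geodesic segment. In case (ii) we first project to $\Sigma$. The result need not be embedded.

\smallskip\noindent\textbf{(1) Angles at the vertices.} We arrange that the angles at each interior vertex add up to at least $2\pi$. In case (ii) the sum is exactly $2\pi$, since the angles are those of the cells around a vertex of $\Sigma$.

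In case (i), let each interior vertex $x$ range independently over its closed long edge $e$, so that the positions form a cube. Let $v_1,\dots,v_r$ be the unit vectors from $x$ to its neighbors, in cyclic order, and let $u_i$ be their projections to the normal plane of $e$. By \eqref{eq:halfplane}, the $u_i$ are non-zero and turn once around the origin, through angles $\alpha_i\in(0,\pi)$. The positive weights $w_i=(\tan(\alpha_{i-1}/2)+\tan(\alpha_i/2))/|u_i|$ satisfy $\sum w_iu_i=0$. Thus $\sum w_iv_i$ is tangent to $e$, and these vectors define a continuous vector field on the cube.

If $x$ is an endpoint of $e$, all $v_i$ point weakly into $N$, because $\partial N$ is totally geodesic. So the vector field points weakly inward along the boundary of the cube, and it has a zero by Brouwer's theorem. At such a zero, the $v_i$ of a vertex lie in no open hemisphere. The closed spherical polygon through them therefore has length at least $2\pi$, as required.

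At a boundary vertex, the two angles add up to at least the angle of the boundary curve, by the triangle inequality. For a polygon $R$ with angles $\theta_i\in[0,\pi]$, put $a(R)=\sum_i(\pi-\theta_i)-2\pi$. Counting vertices, sides and polygons now gives
\begin{equation}\label{eq:GB}
\sum_Ra(R)\le-2\pi\chi(S)+\rho.
\end{equation}

\smallskip\noindent\textbf{(2) Areas of the polygons.} Triangulating $R$ from one vertex and using the triangle inequality for angles shows that $a(R)\ge0$. It also shows that $a(R)$ is at least the area of the triangle spanned by any three consecutive vertices.

Call a corner of $R$ \emph{good} if it lies on a long edge, or if we are in case (i) and $S$ is reduced. A good corner $x$ and its two neighbors $y,y'$ are not collinear. In case (ii) this holds because $y$ and $y'$ lie on the two sides of a convex cell that meet at $x$. In case (i), let $e$ be the edge containing $x$. If $y,y'\notin e$, we use \eqref{eq:halfplane} and the bound on the dihedral angles. Otherwise $e$ is short, one neighbor is an endpoint of $e$, and the other is an interior point of a different side of a convex cell of $\Sigma$.

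Since all boundary vertices stay at distance at least $\eta$ from the vertices of $\Sigma$, the triples $(x,y,y')$ range over a fixed compact set of non-collinear triples. So there is an $\varepsilon_0>0$ that bounds from below both the exterior angle at a good corner and the area of its triangle. A polygon with $g\ge1$ good corners then satisfies
\[
a(R)\ge\max(\varepsilon_0,\ \varepsilon_0g-2\pi)\ge\frac{\varepsilon_0^2}{2\pi+\varepsilon_0}\,g.
\]
Inserting this into \eqref{eq:GB} and letting $\rho\to0$ proves (i) and the first part of (ii).

For the last statement, each point of $c$ on a short edge is joined, in the face over that edge, to a point of $c'$ or to a point on a long edge. Hence $|c|\le|c'|+v|n(S)|$, where $v$ is the maximal valence of a vertex of $\Sigma$. We decrease $\varepsilon$ accordingly.
\end{proof}

From now on we fix this $\varepsilon$. For a steady module $K$ over $\sC(\Sigma)$ and a multicurve $c$, we write $K\la c\ra$ for the complex of Construction \ref{con:insert} with all short edges marked. Propositions \ref{prop:filtration} and \ref{prop:area} give the following.

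\begin{cor}\label{cor:bounds}
Let $X=C(N;-)$, and let $c,c'$ be multicurves. The complexes $X(c)$ and $\sC(\Sigma)(c',c)$ are $\succeq0$ and of finite type. Their Euler characteristics are the convergent state sums $\TV(N;c)$ and $\la c',c\ra:=\TV(\Sigma\times I;c'\sqcup c)$. Moreover,
\[
X\la c\ra\succeq\varepsilon|c|\qquad\text{and}\qquad\sC(\Sigma)(c',-)\la c\ra\succeq\varepsilon(|c|-|c'|).
\]
\end{cor}

Convergent series of this kind for closed surfaces go back to the Yang--Mills measure of \cite{BFK}.

\section{Extension to closed 3-manifolds}\label{sec:closed}
We keep the notation of Section \ref{sec:area}. We first describe $\sH(\Sigma)$ in degree zero, then resolve the module of $N$, and finally glue.

\subsection{The category of a closed surface}
Let $\sH_0$ be the degree zero part of the full subcategory of $\sH(\Sigma)$ on the multicurves. Write $c_\gamma$ for the multiplicity of the simple closed geodesic $\gamma$ in $c$.

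\begin{prop}\label{prop:degreezero}
The category $\sH_0$ is concentrated in homological degree zero, and
\[
\sH_0(c',c)=\bigotimes_\gamma\TL(c'_\gamma,c_\gamma),
\]
compatibly with composition.
\end{prop}
\begin{proof}
By Proposition \ref{prop:area}(ii), only $\gr_0=C(V;c'\sqcup c)$ contributes in degree zero. We compute it by the normalized version of \eqref{eq:handlebody}. Every arc of $c$ or $c'$ in a cell of $\Sigma$ joins two different sides. So every circle on the boundary of a ball contains at least two arcs in faces, and $\kappa(a,a')\le l$. Hence $q^lZ$ is non-negatively graded. The degree zero part of the complex consists of words of length zero, with a basis given by the undotted surfaces $S_a$ all of whose disks are rectangles.

The two long sides of a chain of rectangles cross the same sequence of short edges. Their lifts to $\mathbb H^2$ stay at bounded distance, so they are copies of the same geodesic. Thus $S_a$ is the union, over all $\gamma$, of the product of $\gamma$ with a Temperley--Lieb diagram. Conversely, each such union occurs exactly once. These products compose as in Example \ref{exm:annulus}.
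\end{proof}

In particular, every module over $\sH_0$ is a direct sum of simple projective modules. These are the modules $L_c$ cut out by the idempotents $f_c=\bigotimes_\gamma f_{c_\gamma}$, one for each multicurve. We have
\begin{equation}\label{eq:decomp}
\sH_0(c,-)\cong L_c\oplus\bigoplus_{b\subsetneq c}L_b^{\oplus m_{cb}},
\end{equation}
where $b$ runs over the proper sub-multicurves of $c$ and the multiplicities are finite.

\subsection{A resolution with finitely many terms in each degree}
The test complexes $K\la c\ra$ detect the lowest generators of a module.

\begin{lem}\label{lem:detect}
Let $K$ be a steady module in non-negative homological degrees, with $K(b)\succeq d$ for all multicurves $b$. Let $K_{i,d}$ be the $\sH_0$-module given by its homology in bidegree $(i,d)$. If $i$ is minimal with $K_{i,d}\ne0$ and $K_{i,d}$ contains $L_c$, then $K\la c\ra$ has homology in degree $d$.
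\end{lem}
\begin{proof}
Use the spectral sequence from Construction \ref{con:insert}. A saddle increases the number of trivial circles by at most one. So a term $q^rD$ of the projectors gives a curve $c_D$ with at most $r$ trivial circles. It contributes in degree $d$ only if there are exactly $r$ of them, and then its contribution is $K_{*,d}(b)[r]$, where $b$ is the multicurve of $c_D$. By minimality of $i$, only the terms with $r=1$ can hit $K_{i,d}(c)$.

Such a term comes from a single saddle, along a subarc of a short edge, that creates a trivial circle. The saddle cannot split a trivial circle off one component of $c$, since two transverse geodesic arcs do not form a null-homotopic loop. If it turns one component into one component, both are non-separating. So it merges two components into a trivial circle, and $b$ is obtained from $c$ by deleting two parallel curves. The differential is given by a morphism in $\sH_0(b,c)$, and $f_c$ annihilates every such morphism. Therefore the non-zero image of $f_c$ on $K_{i,d}(c)$ survives.
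\end{proof}

\begin{thm}\label{thm:resolution}
There is a finite or infinite sequence of multicurves $c_\nu$ and integers $d_\nu,h_\nu\ge0$ with the following properties.
\begin{enumerate}[(i)]
\item We have $d_\nu\ge\varepsilon|c_\nu|$, and each value of $d_\nu$ occurs finitely often. The value $0$ occurs once, with $c_\nu=\emptyset$ and $h_\nu=0$.
\item After shrinking $J$, the module $X=C(N;-)$ is quasi-isomorphic to a module with an exhaustive filtration whose subquotients are $q^{d_\nu}\sC(\Sigma)(c_\nu,-)[h_\nu]$.
\end{enumerate}
\end{thm}
\begin{proof}
Call a steady module $K$ in non-negative homological degrees \emph{$d$-tame} if, for every multicurve $b$, the complex $K(b)$ is of finite type and
\[
K(b)\succeq d,\qquad K\la b\ra\succeq\varepsilon|b|.
\]
By Corollary \ref{cor:bounds}, $X$ is $0$-tame. We show that a $d$-tame module can be made $(d+1)$-tame by coning off finitely many representable modules.

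Call $c$ \emph{small} if $\varepsilon|c|\le d$. There are finitely many small multicurves, and each $L_c$ has finite multiplicity in $K_{*,d}$. Suppose that $K_{h,d}$ contains $L_c$ with $c$ small. Choose a cycle in $K(s,c)$ representing a non-zero class in the image of $f_c$. On the part of $J$ after $s$, it defines a module map
\[
q^d\,\sC(\Sigma)\bigl((s,c),-\bigr)[h]\to K.
\]
Its cone is again $d$-tame, by Corollary \ref{cor:bounds} and the inequality $d+\varepsilon(|b|-|c|)\ge\varepsilon|b|$. In degree $d$, the map is injective on the summand $L_c$ of \eqref{eq:decomp} and zero on the other summands. So passing to the cone removes one copy of $L_c$ from $K_{*,d}$ and adds finitely many copies of modules $L_b$ with $b\subsetneq c$. These $b$ are small and have fewer components than $c$.

After finitely many such steps, $K_{*,d}$ contains no $L_c$ with $c$ small. If $K_{*,d}$ were still non-zero, Lemma \ref{lem:detect} would give a multicurve $c$ that is not small and for which $K\la c\ra$ has homology in degree $d$. This contradicts tameness. Hence $K$ is now $(d+1)$-tame.

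Starting with $X$, carry this out for $d=0,1,2,\dots$, choosing the times $s$ increasing and bounded inside $J$. The union $K_\infty$ of the cones is acyclic and contains $X$. Thus $X\simeq(K_\infty/X)[-1]$, which has the required filtration. For $d=0$ only the empty curve is small, and the degree zero part of $\cH(N;\emptyset)$ is $\cH(V;\emptyset)=\QQ$.
\end{proof}

\subsection{Finiteness and the Euler characteristic}
\begin{thm}\label{thm:closed}
Let $N$ be acylindrical. There is a constant $L(N)$ with the following property. Let $M=N\cup_{\partial N}Y$ be closed, where each component of $Y$ is either the product of a closed surface with an interval, or a handlebody all of whose meridians have geodesic length at least $L(N)$ in $\partial N$. Then $C(M)$ is of finite type, $C(M)\succeq0$, and
\begin{equation}\label{eq:sum}
\TV(M)=\sum_\nu(-1)^{h_\nu}q^{d_\nu}\chi_q\bigl(C(Y;c_\nu)\bigr)\ \in\ 1+q\ZZ[[q]].
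\end{equation}
\end{thm}
\begin{proof}
Choose $L(N)$ so that every simple closed geodesic $\gamma$ of length at least $L(N)$ has $|\gamma|\ge2/\varepsilon$. We claim that $C(Y;c)$ is of finite type and $\succeq-\varepsilon|c|/2$ for every multicurve $c$. For the product components this follows from Corollary \ref{cor:bounds}. For a handlebody we use Proposition \ref{prop:handlebody}. A surface $S_a$ has no closed components, so $\chi(S_a)$ is at most its number of disk components. This is at most the number of meridians in $c$, and hence at most $\varepsilon|c|/2$.

By Theorem \ref{thm:gluing}, we have $C(M)\simeq\sB(X,\sC(\partial N),C(Y;-))$. By Theorem \ref{thm:resolution} and \eqref{eq:yoneda}, this is quasi-isomorphic to a filtered complex with subquotients $q^{d_\nu}C(Y;c_\nu)[h_\nu]$. Each of these is of finite type and
\[
q^{d_\nu}C(Y;c_\nu)\succeq d_\nu-\varepsilon|c_\nu|/2\ge d_\nu/2.
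\]
So only finitely many contribute in each degree. In degree zero the only contribution is that of $C(Y;\emptyset)$, which is $\QQ$ by Propositions \ref{prop:handlebody} and \ref{prop:degreezero}.
\end{proof}

Theorem \ref{thmA} follows by taking $Y$ to be a neighborhood of the acylindrical surface in case (i), and the union of the handlebodies in case (ii).

\begin{thm}\label{thm:formula}
Let $\Sigma$ now be an acylindrical surface in a closed oriented 3-manifold $M$, and let $N$ be $M$ cut along $\Sigma$. Let $\Omega_1\subset\Omega_2\subset\cdots$ be an exhaustion of the multicurves on $\Sigma$ by finite sets that are closed under deleting components. Then $G_r=(\la c,c'\ra)_{c,c'\in\Omega_r}$ is invertible over $\ZZ[[q]]$, and
\[
\TV(M)=\lim_{r\to\infty}\ \sum_{c,c'\in\Omega_r}(G_r^{-1})_{cc'}\,\TV(N;c\sqcup c').
\]
\end{thm}
\begin{proof}
By \eqref{eq:decomp}, the reduction of $G_r$ modulo $q$ is the product of a unitriangular integer matrix with its transpose. So $G_r$ is invertible over $\ZZ[[q]]$. It is symmetric, by reflection of $\Sigma\times I$.

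Apply Theorem \ref{thm:resolution} to $N$, whose boundary is $\Sigma\sqcup\Sigma$, and write $c_\nu=b_\nu\sqcup b'_\nu$. Evaluating the resolution on $c\sqcup c'$ and using \eqref{eq:sum}, we get
\[
\TV(N;c\sqcup c')=\sum_\nu(-1)^{h_\nu}q^{d_\nu}\la b_\nu,c\ra\la b'_\nu,c'\ra,\qquad
\TV(M)=\sum_\nu(-1)^{h_\nu}q^{d_\nu}\la b_\nu,b'_\nu\ra.
\]
The sum $\sum_{c,c'\in\Omega_r}\la b,c\ra(G_r^{-1})_{cc'}\la b',c'\ra$ always lies in $\ZZ[[q]]$, and it equals $\la b,b'\ra$ if $b,b'\in\Omega_r$. So the $r$-th term of the limit agrees with $\TV(M)$ modulo $q^D$ as soon as $\Omega_r$ contains the finitely many $b_\nu,b'_\nu$ with $d_\nu<D$.
\end{proof}

\subsection{Examples}
\begin{exm}[States and doubles]
For an acylindrical manifold $N$, put
\[
Z(N)=\sum_\nu(-1)^{h_\nu}q^{d_\nu}c_\nu.
\]
This is an element of the $q$-adic completion of the free $\ZZ[q]$-module on the multicurves in $\partial N$. It satisfies $\la Z(N),c\ra=\TV(N;c)$ for all $c$, which determines it because the pairing is non-degenerate modulo $q$. Let $N'$ be a second acylindrical manifold and $\varphi\colon\partial N\to\partial N'$ a gluing map. Applying Theorem \ref{thm:resolution} to both sides gives
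\[
\TV(N\cup_\varphi N')=\la\varphi_*Z(N),Z(N')\ra.
\]
In particular, the invariant of the double of $N$ is $\la Z(N),Z(N)\ra$.
\end{exm}

\begin{cor}\label{cor:virtual}
Every closed oriented hyperbolic 3-manifold $M_0$ has a finite cover $M$ such that $M$ and all of its finite covers contain acylindrical surfaces. Their derived surface skein complexes are therefore of finite type.
\end{cor}
\begin{proof}
The existence of the cover is a standard consequence of two theorems. By Kahn--Markovi\'c \cite{KM}, the group $\pi_1(M_0)$ contains a quasi-Fuchsian subgroup $H$ isomorphic to the group of a closed orientable surface. By Agol \cite{Ag}, finitely generated subgroups of $\pi_1(M_0)$ are separable. By Scott's criterion \cite{Sc}, a compact neighborhood $\Sigma\times I$ of the convex core of $\mathbb H^3/H$ then embeds in a finite cover $M$.

Its lifts to $\mathbb H^3$ are disjoint convex sets. No non-trivial element of $\pi_1(M)$ preserves two of them, since its axis would lie in both. So $M$ cut along $\Sigma$ contains no essential annulus. It is also irreducible and atoroidal, with incompressible boundary. By Thurston's hyperbolization theorem it carries a hyperbolic metric with totally geodesic boundary. This property passes to finite covers, and Theorem \ref{thm:closed} applies.
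\end{proof}

\end{document}
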